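\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E\,}
\newcommand{\ecal}{\mathcal E}
\newcommand{\wcal}{\mathcal W}
\newcommand{\ccal}{\mathcal C}
\newcommand{\kcal}{\mathcal K}
\newcommand{\acal}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\renewcommand{\phi}{\varphi}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\begin{document}
\title[Random analytic landscapes]{Sharp phase transition for random analytic landscapes on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

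\begin{abstract}
We study the connectivity of the set $\{|s_n|_{h^n}>u\}$, where $s_n$ is a random holomorphic section of the $n$th power of a positive line bundle over a compact K\"ahler manifold of dimension $m$, in the spherical or the normalized Gaussian ensemble. We prove that there is a sharp transition at a level $u_c\in(0,\infty)$ which depends only on $m$. Above $u_c$ every component has diameter $O(n^{-1/2}\log n)$. Below $u_c$ there is exactly one component of macroscopic volume, and its volume has a universal limit. The main step is the sharpness of the percolation transition for the modulus of the Gaussian entire function on $\C^m$, a field with neither positive association nor finite energy.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the landscape $y=|s_n(z)|_{h^n}$ of a random holomorphic section of large degree $n$. When the landscape is flooded up to height $u$, does the dry land consist of small islands, or does it contain a continent? Feng and Zelditch \cite{FZ1} found the limiting distribution of the critical values, which are the levels where the topology of the land changes. They presented this as a first step towards the topography of the landscape, and asked about its connectivity at sea levels below the highest peaks. We answer the question at every fixed level but one. Theorem \ref{model} establishes a sharp percolation transition for the scaling limit on $\C^m$. Theorem \ref{main} shows that the same critical level governs every polarized K\"ahler manifold of dimension $m$.

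We first fix notation. Let $(L,h)\to M$ be a positive Hermitian holomorphic line bundle over a compact connected complex manifold of dimension $m\geq1$, and put $d=2m$. The K\"ahler form is $\omega=-\frac i2\partial\bar\partial\log h$, and $dV$ is its volume form, normalized to have mass one. These data define an $L^2$ norm on $H^0(M,L^n)$. As in \cite{FZ1}, the \emph{spherical ensemble} is Haar measure on the unit sphere. The \emph{normalized Gaussian ensemble} is the unitarily invariant Gaussian measure with $\E\|s_n\|^2=1$. We write $H_n=|s_n|_{h^n}$.

On the scale $n^{-1/2}$ the landscape $H_n$ converges in law to
\begin{equation}\label{GEF}
H=|f|,\qquad f(z)=e^{-|z|^2/2}\sum_{\alpha\in\mathbb N^m}c_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad z\in\C^m=\R^d,
\end{equation}
where the $c_\alpha$ are independent standard complex Gaussians. Put $\ecal_u=\{H>u\}$. Let $\theta(u)$ be the probability that $0$ lies in an unbounded component of $\ecal_u$, and let
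$$u_c=u_c(m)=\sup\{u:\theta(u)>0\}.$$
We denote closed balls by $B_R(x)$, with $B_R=B_R(0)$. We write ``$S\lr S'$ in $\wcal$'' if a path in $\wcal$ joins $S$ to $S'$. Positive constants $c,C$ may depend on $m$, on the levels and on $(M,L,h)$.

\subsection{Statement of results}

\begin{thm}\label{model}
For every $m\geq 1$ we have $0<u_c<\infty$, and the following hold.
\begin{enumerate}
\item[(a)] If $u>u_c$, then $\PP(B_R\lr\partial B_{2R}\text{ in }\ecal_u)\leq Ce^{-cR}$.
\item[(b)] If $0<u<u_c$, then almost surely $\ecal_u$ has exactly one unbounded component $\ccal_u$, and
$$\PP(\ccal_u\cap B_R=\emptyset)\leq Ce^{-cR^{2m-1}}.$$
\item[(c)] The function $\theta$ is continuous on $(0,u_c)$. If $0<u<u_c$ and $\gamma>0$, then with probability tending to one as $R\to\infty$, a single component of $\ecal_u\cap B_{dR}$ contains all of $\ccal_u\cap B_R$ except for a set of volume at most $\gamma R^d$.
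\end{enumerate}
\end{thm}

Let $V_1\geq V_2\geq\cdots$ be the volumes of the components of $\{H_n>u\}\subset M$.

\begin{thm}\label{main}
In both the spherical and the normalized Gaussian ensemble, the following hold as $n\to\infty$.
\begin{enumerate}
\item[(a)] If $u>u_c$, then with probability tending to one, every component of $\{H_n>u\}$ has diameter at most $Cn^{-1/2}\log n$.
\item[(b)] If $0<u<u_c$, then $V_1\to\theta(u)>0$ and $V_2\to0$ in probability.
\item[(c)] If $m=1$ and $0<u<u_c$, then with probability tending to one, all components of $\{H_n>u\}$ but the largest, and all components of $\{H_n\leq u\}$, have diameter at most $Cn^{-1/2}\log n$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not compute $u_c$ or treat the level $u=u_c$. For $m\geq2$ and $u<u_c$ we bound the volumes of the smaller components but not their diameters. For $m\geq 2$ the sea $\{H_n<u\}$ is always connected, because each of its components contains a zero of $s_n$ and an ample divisor is connected.
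\end{rem}

\subsection{Related results and methods}

The highest peak of $H_n$ has height asymptotic to $\sqrt{m\log n}$ \cite{SZ,FZ2}. Sun \cite{Su} computed the expected Euler characteristic of the land at extremely high levels. We know of no earlier sharpness theorem for the modulus of a Gaussian holomorphic function, even when $m=1$.

Much more is known about excursion sets of \emph{real} Gaussian fields. In the plane the critical level is $0$, the self-dual level \cite{RV,MRV}, and Muirhead and Wigman \cite{MW} studied the giant component on the two-sphere. In all dimensions, sharpness was proved by Severo \cite{Se1} for convolutions of white noise with a nonnegative kernel, including the real Bargmann--Fock field. That is the closest earlier result to Theorem \ref{model}. It uses the FKG inequality, and it raises the field by adding a positive function. Muirhead \cite{Mu} proved subcritical sharpness without positive correlations, for fields with a finite-range decomposition. Analytic fields have no such decomposition.

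The field $H$ is not Gaussian and has no self-duality. No fixed function added to $f$ raises $H$. The FKG inequality is false for it. Indeed, if $H>u$ on $B_R$, then $\log H+|z|^2/2$ is harmonic there, so $H(0)\geq ue^{R^2/2}$. This has probability $\exp(-u^2e^{R^2})$, whereas FKG would give a lower bound $\exp(-CR^d)$.

Our main new tool is a surgery on holomorphic functions (\S\ref{SURG}). It floods or drains a given ball without essentially damaging the connections around it. We multiply by a slowly varying function, project back to holomorphic functions, and repair the paths with Beurling's estimate. The surgery tolerates polynomially large values of the field, and this allows a recursion over scales to close in every dimension (\S\ref{NOISE}). We conclude that a small change of level outweighs the insertion or deletion of a sparse random set of cubes.

The rest of the proof adapts known ideas. Comparison with a noisy finite-range model by interpolation comes from \cite{DGRS,Se1}. For that model we use the arguments of Duminil-Copin, Raoufi and Tassion \cite{DRT} and of Grimmett and Marstrand \cite{GM}. Hypercontractivity for threshold levels was used in \cite{Ri,MRV}, and Russo-type inequalities related to \eqref{russo} appear in \cite{DM,Mu}. The uniqueness proof follows the scheme of \cite{BK,Se2}, with a multiplicative perturbation in place of a shift.

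\section{Background on the Fock space and the Szeg\"o kernel}\label{BACK}

\subsection{Fock functions}
A \emph{Fock function} is a function $g=Ge^{-|z|^2/2}$ with $G$ entire. We use the inner product of $L^2(\pi^{-m}dz)$. The orthogonal projection $\Pi$ onto square integrable Fock functions has the kernel
$$\Pi(z,z')=e^{z\cdot\bar z'-|z|^2/2-|z'|^2/2},\qquad|\Pi(z,z')|=e^{-|z-z'|^2/2}.$$
This kernel reproduces Fock functions of exponential growth, and it is the covariance of $f$. The magnetic translations $\tau_xg(z)=e^{i\operatorname{Im}(z\cdot\bar x)}g(z-x)$ commute with $\Pi$ and preserve the law of $f$. The field $H$ is stationary, ergodic and $U(m)$-invariant.

We use a standard construction of Gabor analysis \cite{Gro}.

\begin{lem}\label{frame}
There is a Fock function $\phi$ with $|\phi(z)|\leq Ce^{-|z|}$ such that the functions $\phi_y=\tau_y\phi$, $y\in\Z^d$, satisfy $\sum_y\phi_y(z)\overline{\phi_y(z')}=\Pi(z,z')$.
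\end{lem}

\begin{proof}
By taking tensor products we may assume $m=1$. For Fock functions $g\in L^2$, Poisson summation gives
$$\mathcal Sg:=\frac1\pi\sum_{y\in\Z^2}g(y)\Pi(\cdot,y)=\sum_{\mu\in\pi\Z^2}e^{-|\mu|^2/2}\tau_\mu g.$$
We have $\sum_{\mu\neq0}e^{|\mu|-|\mu|^2/2}<0.7$. So the binomial series gives $\mathcal S^{-1/2}=\sum a_\mu\tau_\mu$ with $\sum|a_\mu|e^{|\mu|}<\infty$. Since $\mathcal S$ commutes with the $\tau_y$, we can take $\phi=\pi^{-1/2}\mathcal S^{-1/2}\Pi(\cdot,0)$.
\end{proof}

Put $f_\xi=\sum_y\xi_y\phi_y$. From now on we realize \eqref{GEF} as $f=f_\xi$, with independent standard complex Gaussians $\xi_y$, $y\in\Z^d$.

\subsection{K\"ahler manifolds}
We multiply distances on $M$ by $\sqrt n$ for the rest of the article. In the normalized Gaussian ensemble we need two facts.
\begin{enumerate}
\item[(S1)] For any points $x_n\in M$, the function $H_n$, read in normal coordinates at $x_n$, converges in law to $H$ for the topology of locally uniform convergence. This follows from the scaling asymptotics of the Szeg\"o kernel \cite{BSZ}.
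\item[(S2)] The covariance kernel is at most $Ce^{-c\dist(z,z')}$ in norm, uniformly in $n$ \cite{MM}.
\end{enumerate}

\subsection{Decoupling}
The next lemma holds for $H$ on $\C^m$ and for $H_n$ on $M$. Suppose that for each point $x$ we are given a set $\mathcal B_x$ of functions on $B_R(x)$. Call $x$ \emph{bad} if the landscape belongs to $\mathcal B_x$. Call $x$ \emph{nearly bad} if the landscape is within $2R^{-4}$ of $\mathcal B_x$ in the uniform norm.

\begin{lem}\label{dec}
Let $R$ be large, and on $M$ let $n\geq n_0(R)$. Suppose that each point is nearly bad with probability at most $\gamma$. Then $j$ given points at mutual distances greater than $4R$ are all bad with probability at most $(16(\gamma+e^{-R}))^{j/2}$.
\end{lem}

\begin{proof}
Up to a bounded normalizing factor, the Gaussian field is the Szeg\"o projection of a complex white noise $W$. Call the points $x_i$. Write the field as $g_i+g_i'$, where $g_i$ is the projection of the noise in $B_{2R}(x_i)$. The $g_i$ are independent. For a set $I$ of indices, the sub-mean value inequality gives
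$$\sum_{i\in I}\sup_{B_R(x_i)}|g_i'|^2\leq C\sum_{i\in I}\int_{B_{R+1}(x_i)}|g_i'|^2=C\|\mathcal TW\|^2 .$$
The kernel of the operator $\mathcal T$ is bounded by $Ce^{-c\dist(z,z')}$. It vanishes unless $z\in\bigcup_IB_{R+1}(x_i)$ and $\dist(z,z')\geq R-1$. Hence $\|\mathcal T\|^2\leq Ce^{-cR}$ by Schur's test, and $\|\mathcal T\|^2_{HS}\leq C|I|e^{-cR}$. It follows that $\E\exp(e^{cR/2}\|\mathcal TW\|^2)\leq e^{|I|}$. So all the suprema with $i\in I$ exceed $R^{-4}$ with probability at most $e^{-R|I|}$.

If $x_i$ is bad, then either its supremum exceeds $R^{-4}$, or $|g_i|$ is within $R^{-4}$ of $\mathcal B_{x_i}$. The events of the second kind are independent, and each has probability at most $\gamma+e^{-R}$. If all the points are bad, one of the two kinds occurs for at least $j/2$ indices.
\end{proof}

By passing to a sparser subset we get, for every $cR$-separated set of points,
\begin{equation}\label{peierls}
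\PP(j\text{ given points are all bad})\leq\gamma_1^j,
\end{equation}
where $\gamma_1\to0$ as $\gamma\to0$ and $R\to\infty$. This is the input for Peierls' counting argument \cite{Gr}.

\begin{cor}
$0<u_c<\infty$.
\end{cor}

\begin{proof}
Fix a large $R$, and call $x$ bad if $\sup_{B_R(x)}H>u$. For large $u$, \eqref{peierls} excludes infinite chains of bad points in a net. Thus $u_c<\infty$.

On a unit segment, $\PP(\min H\leq t)\leq C\sqrt t$. Indeed, the Lipschitz constant of $H$ there exceeds $t^{-1/2}$ with probability at most $C\sqrt t$, and $\PP(H(z)\leq2t)\leq4t^2$ at each point of a $t^{3/2}$-net. Now call a vertex of a planar grid $R\Z^2$ bad if $H\leq R^{-4}$ somewhere on the four edges at that vertex. Then $\gamma\leq C/R$. For large $R$, Peierls' argument gives an infinite path of good vertices. Thus $u_c>0$.
\end{proof}

\section{Surgery on Fock functions}\label{SURG}

This section is deterministic. Fix $b>0$. Let $k$ be an integer, large in terms of $m$ and $b$, and put
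$$J=d+1,\qquad\ell=\sqrt k,\qquad\kappa=(\log k)^{-4},$$
$$w(z)=e^{-(|z|-k)_+/\ell},\qquad N_i=k^Je^{(i-k)/\ell}.$$
A function is \emph{negligible} if it is $O(k^{-1}w^3)$. If a sequence $\zeta$ is negligible, so is $f_\zeta$. A family $e_y\geq0$, $y\in\Z^d$, is \emph{tame} if $\sum_{|y|\leq i}e_y\leq N_i$ for all integers $i\geq k$. In that case
\begin{equation}\label{tame}
e_y\leq Ck^J/w(y),\qquad\sum_yw(y)^2e_y\leq Ck^J,
\end{equation}
the second bound by summation by parts.

Let $\alpha,\beta:\R^d\to[0,b]$. We say that $\beta$ \emph{shadows} $\alpha$ if the following holds with a constant $C=C(m,b)$. For every path $P$ with endpoints outside $B_{2k}$ there is a path $P'\subset P\cup B_{2k}$ with the same endpoints, such that each $z'\in P'$ admits a $z\in P$ with
$$|z-z'|\leq C\kappa w(z')^3,\qquad\beta(z')\geq\alpha(z)-C\kappa w(z')^3 .$$
The result of this section is:

\begin{prop}\label{surgery}
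Suppose that $(|\xi_y|^2)$ is tame, and let $f=f_\xi$. Let $\alpha^+=b$ and $\alpha^-=0$ on $B_k$, and let $\alpha^\pm=|f|\wedge b$ elsewhere. There are sequences $\zeta^\pm$, supported in $B_{k+5\ell}$ and satisfying $\|\zeta^\pm\|_2^2\leq Ck^{J+1/10}$, with the following property. Suppose that $\xi'=\xi$ outside $B_{k+5\ell}$ and that $|\xi'_y-\xi_y-\zeta^\pm_y|\leq1/k$ inside. Put $g=f_{\xi'}$. Then
\begin{enumerate}
\item[$(+)$] in the case of $\zeta^+$, the function $|g|\wedge b$ shadows $\alpha^+$;
\item[$(-)$] in the case of $\zeta^-$, the function $\alpha^-$ shadows $|g|\wedge b$.
\end{enumerate}
\end{prop}

\subsection{Repairing paths}
The distance allowed in the next lemma depends only logarithmically on the size of $g$. This is the essential gain from holomorphy.

\begin{lem}\label{glue}
Let $g$ be a Fock function with $|g|\leq K$ on $B_\kappa(z)$. Suppose that $|g(z)|,|g(z')|\geq a>0$ and
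$$|z-z'|\leq c\kappa^3\big(1+\log(K/a)\big)^{-2},$$
where $c$ is a small absolute constant. Then $z$ and $z'$ are joined by a path in $B_\kappa(z)$ on which $|g|\geq ae^{-2\kappa}$.
\end{lem}

\begin{proof}
After a magnetic translation, $z=0$ and $g=Ge^{-|\cdot|^2/2}$. Let $\Delta$ be the closed disc of radius $\kappa$ in the complex line through $0$ and $z'$. Let $O\ni0$ and $O'\ni z'$ be components of $\Delta\cap\{|G|>ae^{-\kappa}\}$. It suffices to show that $O=O'$.

Suppose not. Put $\psi=\log(|G|e^{\kappa}/a)$ on $O$ and $\psi=0$ elsewhere in $\Delta$. This function is subharmonic, $\psi(0)\geq\kappa$, and $\psi\leq2+\log(K/a)$. By the maximum principle $O'$ contains a path from $z'$ to $\partial\Delta$, and $\psi$ vanishes on that path. By Beurling's projection theorem \cite[Ch.~III, \S9]{GaM}, the harmonic measure of $\partial\Delta$ at $0$, in the complement of the path, is at most $C(|z'|/\kappa)^{1/2}$. Thus $\kappa\leq C(|z'|/\kappa)^{1/2}(2+\log(K/a))$, a contradiction.
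\end{proof}

\begin{lem}\label{reroute}
Let $g$ be a Fock function with $|g|\leq k^J$ on $B_{k+9\ell}$, and let $\alpha:\R^d\to[0,b]$. Suppose that
\begin{enumerate}
\item[(i)] each $z\in B_{k+8\ell}$ is within $\kappa^4$ of a point $z'$ with $|g(z')|\geq\alpha(z)-\kappa$;
\item[(ii)] $|g|\geq\alpha-\kappa w^3$ outside $B_{k+7\ell}$.
\end{enumerate}
Then $|g|\wedge b$ shadows $\alpha$.
\end{lem}

\begin{proof}
The part of $P$ in $B_{k+7\ell}$ is covered by finitely many non-overlapping subarcs which lie in $B_{k+8\ell}$ and end outside $B_{k+7\ell}$. We keep the rest of $P$. On each subarc choose successive points $z_i$ at distances at most $\kappa^4$. Take $z_i'$ as in (i), with $z_i'=z_i$ at the two ends, as (ii) allows.

Let $a=\min(\alpha(z_i),\alpha(z_{i+1}))-\kappa$. If $a<\kappa$, join $z_i'$ to $z_{i+1}'$ by a segment. Otherwise join them by Lemma \ref{glue}, which applies because $3\kappa^4=o(\kappa^3/\log^2k)$. In either case the new piece stays within $2\kappa$ of both $z_i$ and $z_{i+1}$, and $|g|\geq a-C\kappa$ on it. Since $w\geq e^{-9}$ there, the lemma follows.
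\end{proof}

\subsection{Slowly varying multipliers}

\begin{lem}\label{toep}
Let $(|\xi_y|^2)$ be tame and $f=f_\xi$. Let $\chi$ be smooth and equal to $1$ outside $B_{k+4\ell}$, with derivatives of each order $i\geq0$ bounded by $C_ik^{1/20}\ell^{-i}$. Then for $z\in B_{k+9\ell}$,
\begin{equation}\label{comm}
|\Pi(\chi f)(z)-\chi(z)f(z)|\leq k^{-1/4}\Big(1+\sup_{B_{\kappa^5}(z)}|f|\Big).
\end{equation}
Moreover, there is a sequence $\zeta$ supported in $B_{k+5\ell}$, with $\|\zeta\|_2^2\leq Ck^{J+1/10}$, such that $f_{\xi+\zeta}-\Pi(\chi f)$ is negligible.
\end{lem}

\begin{proof}
We have $|f(z)|^2\leq C\sum_ye^{-|z-y|}|\xi_y|^2$. So \eqref{tame} gives
\begin{equation}\label{size}
|f|\leq Ck^{J/2}/w,\qquad\int_{B_{k+4\ell}}|f|^2\leq Ck^J .
\end{equation}
Translate $z$ to $0$ and write $f=Fe^{-|\cdot|^2/2}$. Then $\Pi(\chi f)(0)=\pi^{-m}\int\chi Fe^{-|\cdot|^2}$. Expand $\chi$ at $0$ to order $J$. The constant term gives $\chi(0)f(0)$. The other terms give derivatives of $F$ at $0$ of order at most $J$, with coefficients $O(k^{1/20}/\ell)$. By Cauchy's estimates, these derivatives are $O(\kappa^{-5J}\sup_{B_{\kappa^5}}|f|)$. By \eqref{size}, the remainder contributes $O(k^{1/20}\ell^{-J-1}k^{J/2})=O(k^{1/20}/\ell)$. This proves \eqref{comm}.

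By Lemma \ref{frame}, $\Pi(\chi f)=f+\sum_y\langle(\chi-1)f,\phi_y\rangle\phi_y$. The squared moduli of the coefficients sum to at most $\|(\chi-1)f\|^2\leq Ck^{J+1/10}$. For $|y|>k+5\ell$ the coefficients are at most $k^Ce^{-(|y|-k-4\ell)}$, hence negligible. We discard those and let $\zeta$ consist of the others.
\end{proof}

\subsection{Proof of Proposition \ref{surgery}}
In both cases, the stated support and size of $\zeta^\pm$ imply that $|f|,|g|\leq k^J$ on $B_{k+9\ell}$ and that $g-f$ is negligible outside $B_{k+7\ell}$. So only hypothesis (i) of Lemma \ref{reroute} needs checking. The errors of size $1/k$ in $\xi'$ have a negligible effect.

$(-)$ Take $0\leq\chi\leq1$ with $\chi=0$ on $B_{k+3\ell}$, and let $\zeta^-$ be given by Lemma \ref{toep}. By \eqref{comm},
$$|g(z)|\leq(1+k^{-1/4})\sup_{B_{\kappa^5}(z)}|f|+Ck^{-1/4}\qquad(z\in B_{k+8\ell}).$$
So Lemma \ref{reroute}, applied to the Fock function $f$, shows that $|f|\wedge b$ shadows $|g|\wedge b$. Also $|g|\leq\kappa$ on $B_{k+1}$, by the Gaussian decay of $\Pi$. We may therefore replace $|f|\wedge b$ by $0$ on $B_k$.

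$(+)$ Take $\chi\geq1$ with $\chi=k^{1/20}$ on $B_{k+3\ell}$. To the sequence of Lemma \ref{toep} we add the coefficients of a function
$$g_0=k^{1/40}\sum_{|y|\leq k+\ell}\xi''_y\phi_y,\qquad|\xi''_y|\leq\log(k+|y|).$$
We choose $g_0$ so that $|\Pi(\chi f)+g_0|\geq b+1$ somewhere in every ball $B_{\kappa^4}(z)$ with $z\in B_k$.

To see that this is possible, let all the $\xi''_y$ be independent standard Gaussians. The bounds on $|\xi_y''|$ hold for all $y$ with probability $1-o(1)$, and then $g_0-k^{1/40}f_{\xi''}$ is negligible on $B_{k+1}$. Suppose that $|\Pi(\chi f)+k^{1/40}f_{\xi''}|\leq b+2$ on a given ball of radius $\kappa^4/2$. Translate its center to $0$, expand $f_{\xi''}$ as in \eqref{GEF}, and put $I=20(d+1)$. By Cauchy's estimates, the coefficients of $1,z_1,\dots,z_1^{I-1}$ lie in prescribed discs of radius $C\kappa^{-4I}k^{-1/40}$. This has probability at most $k^{-d-1}(\log k)^C$. A union bound over a $\kappa^4/2$-net of $B_k$ shows that $g_0$ exists.

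Now (i) holds for $z\in B_k$. It is trivial at points outside $B_k$ where $|f|\leq\kappa$. Let $z$ be any other point of $B_{k+8\ell}$. Starting from $z$, move repeatedly by at most $\kappa^5$ to a point where $|f|$ is more than twice as large, for as long as this is possible. By \eqref{size} there are $O(\log k)$ steps. We end at a point $z'$ within $\kappa^4$ of $z$, where \eqref{comm} gives
$$|\Pi(\chi f)(z')|\geq(\chi(z')-2k^{-1/4})|f(z)|-k^{-1/4}.$$
If $z'\in B_{k+3\ell}$, the right side is at least $\frac12\kappa k^{1/20}$, while $|g_0|\leq Ck^{1/40}\log k$. So $|g(z')|\geq b$. Otherwise $g_0$ is negligible at $z'$, and $|g(z')|\geq\alpha^+(z)-\kappa$. \qed

\section{Stability under sparse noise}\label{NOISE}

For $y\in\Z^d$ let $q_y=y+[-\frac12,\frac12]^d$ and $q_y^+=y+(-1,1)^d$. Let $\wcal$ be a random open set. We form $\wcal\oplus p$ by adding each $q_y^+$ with probability $p$. We form $\wcal\ominus p$ by deleting each $q_y$ with probability $p$. Every such operation uses fresh independent randomness.

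For a compact set $S$, let $S^*$ be its closed neighborhood of radius $\diam(S)/100$. We write $\wcal\preceq\wcal'$ if there are $C,c>0$ such that
$$\PP(S\lr S'\text{ in }\wcal\cap D)\leq\PP(S^*\lr S'^*\text{ in }\wcal'\cap D^*)+Ce^{-cR^d}$$
for all $R$ and all compact $S,S',D$ of diameter at least $R$ with $S^*\cap S'^*=\emptyset$. In this section we prove:

\begin{prop}\label{stable}
For $0<v<u$ there is $\ep>0$ such that $\ecal_u\oplus\ep\preceq\ecal_v$ and $\ecal_u\preceq\ecal_v\ominus\ep$.
\end{prop}

\subsection{An interpolating model}
Put $\delta=(u-v)/3$ and $b=2u$. Let $\psi_y=\psi(\cdot-y)$ be a Lipschitz partition of unity with $\psi_y$ supported in $q_y^+$. Let $\vartheta_y=(1-\dist(\cdot,q_y^+))_+$. Both functions are supported in $B_{r_0}(y)$, where $r_0=1+\sqrt d$. We introduce the following variables, independent of each other and of $\xi$:
\begin{itemize}
\item $U_y\in(0,1)$ with density proportional to $e^{-Q}$, where $Q(U)=\exp\frac1{U(1-U)}$;
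\item Bernoulli variables $\eta_y$, with arbitrary parameters in $[0,\frac12]$;
\item a level $t\in(\delta,b)$ with a smooth compactly supported density $\lambda$.
\end{itemize}
Fix one of the two signs, and set
\begin{equation}\label{Theta}
\Theta=|f|\wedge b+\delta\sum_yU_y\psi_y\pm2b\max_y\eta_y\vartheta_y .
\end{equation}
The last two terms have a bounded Lipschitz constant.

Fix compact sets $S,S',D$. Let $T$ be the supremum of $\min_P\Theta$ over paths $P\subset D$ from $S$ to $S'$; we may assume that such paths exist. Let $A=\{T>t\}$. It involves only finitely many of the $U_y$ and $\eta_y$. Put
$$\iota_y=\PP(\text{resampling $\xi_y$ changes }1_A)+\E\Big[\lambda(T)\frac{\partial T}{\partial U_y}\Big].$$
Let $\Psi$ be the distribution function of $t$, and let $T'$ be the value of $T$ after resampling $\xi_y$. The first term equals $\E|\Psi(T)-\Psi(T')|$. By the Gaussian $L^1$ Poincar\'e inequality, it is at most $C\,\E[\lambda(T)|\nabla_{\xi_y}T|]$. The function $T$ is $C$-Lipschitz for the supremum norm of $(\xi,U)$. So by Rademacher's theorem its gradient has $\ell^1$ norm at most $C$ almost surely. Hence
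\begin{equation}\label{russo}
\sum_y\iota_y\leq C\,\E\lambda(T).
\end{equation}

For $x\in\Z^d$ we define events $A_k^+(x)$ and $A_k^-(x)$ like $A$, after two changes in \eqref{Theta}. We set $\eta_y=0$ for $|y-x|\leq k-r_0$. On $B_k(x)$ we replace $|f|\wedge b$ by $b$ for $A_k^+$, and by $0$ for $A_k^-$. With either sign in \eqref{Theta},
$$A^-_{k+1}\subset A_k^-\subset A\subset A_k^+\subset A^+_{k+1}.$$
Whatever the values $U_y\in(0,1)$, the whole ball $B_{k-2r_0}(x)$ lies above level $t$ in the definition of $A_k^+$, and below it in the definition of $A_k^-$. Put $\Piv_k(x)=A_k^+(x)\setminus A_k^-(x)$ and $p_k(x)=\PP(\Piv_k(x))$.

\subsection{The pivotal estimate}

\begin{lem}\label{key}
Let $r_x=\dist(x,S\cup S'\cup D^c)$. There are $k_0,C,c$, depending only on $m,u,v$, such that for every finite $\Lambda\subset\Z^d$,
$$\sum_{x\in\Lambda}p_{k_0}(x)\leq C\,\E\lambda(T)+C\sum_{x\in\Lambda}e^{-cr_x^{d+1}}.$$
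\end{lem}

\begin{proof}
Fix $x$ and a large $k$ with $2k<r_x$. After a magnetic translation $x=0$, and we use the notation of \S\ref{SURG}. Put
$$e_y=|\xi_y|^2+Q(U_y),\qquad E_i=\sum_{|y|\leq i}e_y,\qquad I_k=\sum_yw(y)^3\iota_y .$$
Let $G$ be the event that $(e_y)$ is tame. Since $\E e^{e_y/2}<\infty$ and $N_i\geq i^{d+1}$, we have
\begin{equation}\label{tail}
\PP(E_i>N_i)\leq e^{-N_i/4}\qquad(i\geq k).
\end{equation}

\emph{Step 1: shifting $U$.} Let $\sigma_y=(\log k)^{-3}w(y)^3$. Adding $\sigma$ to $U$ raises $\Theta$ by at least $c(\log k)^{-3}w^3$, which is much larger than $\kappa w^3$. On $G$, \eqref{tame} gives
$$\frac1{U_y(1-U_y)}\leq C\log k+\log\frac1{w(y)},\qquad\text{so}\qquad\frac{\sigma_y}{U_y^2(1-U_y)^2}\leq\frac{Cw(y)^2}{\log k}.$$
Hence for $|a|\leq1$ the values $U_y+a\sigma_y$ remain in $(0,1)$, and
$$\sum_y|Q(U_y+a\sigma_y)-Q(U_y)|\leq\frac C{\log k}\sum_yw(y)^2e_y\leq\frac{Ck^J}{\log k}.$$
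Put $\Gamma=\exp(Ck^J/\log k)$. Let $\Phi\geq0$ be a function of all our variables which involves finitely many $U_y$. A change of variables gives
\begin{equation}\label{shift}
\E[1_G\,\Phi(U+a\sigma)]\leq\Gamma\,\E\Phi .
\end{equation}
Let $G_0$ be the part of $G$ on which $A$ holds at $U+\sigma$ and fails at $U-\sigma$. Differentiating $\Psi(T(U+a\sigma))$ in $a$ and using \eqref{shift}, we get
\begin{equation}\label{flip}
\PP(G_0)=\E\big[1_G\big(\Psi(T(U+\sigma))-\Psi(T(U-\sigma))\big)\big]\leq\Gamma I_k .
\end{equation}

\emph{Step 2: tame configurations.} The event $\Piv_k\cap G$ is independent of the $\eta_y$ with $|y|\leq k-r_0$. At the cost of a factor $2^{Ck^d}$ we may assume that these vanish. Then $A_k^\pm$ is obtained from $A$ by putting $\alpha^\pm$ in place of $|f|\wedge b$. Outside $G_0$ there are two cases.

Suppose that $A$ fails at $(\xi,U+\sigma)$. Since $A_k^+$ holds at $(\xi,U)$, Proposition \ref{surgery}$(+)$ shows that $A$ holds at $(\xi',U+\sigma)$ for every $\xi'$ described there. Indeed, the new path stays in $D$ because $2k<r_x$. Its loss of height, including the loss in the Lipschitz terms of \eqref{Theta}, is $O(\kappa w^3)$, and the shift makes up for it.

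Suppose instead that $A$ holds at $(\xi,U-\sigma)$. Since $A_k^-$ fails at $(\xi,U)$, Proposition \ref{surgery}$(-)$ shows in the same way that $A$ fails at $(\xi',U-\sigma)$.

Now resample $\xi$ in $B_{k+5\ell}$. We obtain a sequence $\xi'$ of the required kind with probability at least $\exp(-Ck^{J+1/10})$. Let $\Phi$ be the conditional probability that this resampling changes $1_A$. By resampling one coordinate at a time, $\E\Phi\leq CI_k$. Thus \eqref{shift} and \eqref{flip} give
\begin{equation}\label{step2}
\PP(\Piv_k\cap G)\leq\exp(k^{J+1/5})\,I_k .
\end{equation}

\emph{Step 3: the other configurations.} Outside $G$ there is almost surely a largest $j\geq k$ with $E_j>N_j$. Call the corresponding event $F_j$. On $F_j$ we have $E_j\leq N_{j+1}\leq2N_j$. Obtain $(\xi',U')$ by resampling both $\xi$ and $U$ in $B_j$. By \eqref{tail}, with probability at least $\frac12$ the new variables satisfy $E_i'\leq N_i$ for $k\leq i\leq j$. Assume that this happens, together with $\Piv_k\cap F_j$. Then $(\xi',U')\in G$, because $E_i'\leq E_i$ for $i>j$.

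Put $k_j=2j-k+\lceil\ell\rceil$. For $|z|\geq k_j$ we have $|z|-j\geq(|z|-k+\ell)/2$. So
$$|f_{\xi'}(z)-f_\xi(z)|\leq CN_j^{1/2}e^{-(|z|-j)/2}$$
is negligible there. The change of $U$ only affects $B_{k_j-2r_0}$, where it plays no role in $A^\pm_{k_j}$. Therefore $A_{k_j}^+$ holds at $(\xi',U'+\sigma)$, and $A^-_{k_j}$ fails at $(\xi',U'-\sigma)$.

If $A$ fails at $(\xi',U'+\sigma)$, then $\Piv_{k_j}$ holds there. If $A$ holds at $(\xi',U'-\sigma)$, then $\Piv_{k_j}$ holds there. In the remaining case $(\xi',U')$ lies in $G_0$. These three events are independent of the original event $\{E_j>N_j\}$. By \eqref{tail}, \eqref{shift} and \eqref{flip},
\begin{equation}\label{step3}
\PP(\Piv_k\cap F_j)\leq2e^{-N_j/4}\,\Gamma\,(2p_{k_j}+I_k)\leq e^{-N_j/5}(p_{k_j}+I_k).
\end{equation}

\emph{Step 4: the recursion.} Let $\Omega(k)=\exp(k^{J+1/4})$. With $a=(j-k)/\ell$ we have $k_j-k\leq2(1+a)\ell$. Hence
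$$\log\frac{\Omega(k_j)}{\Omega(k)}\leq Ck^{J-1/4}(1+a)^{J+1}\leq\frac{k^Je^a}{10}=\frac{N_j}{10}.$$
So $\sum_{j\geq k}e^{-N_j/5}\Omega(k_j)\leq\frac12\Omega(k)$ for $k\geq k_0$, if $k_0$ is large.

We restore $x$ to the notation and put $Z(x)=\sup_{k\geq k_0}p_k(x)/\Omega(k)\leq1$. Use \eqref{step2} and \eqref{step3} when $2k<r_x$, and $p_k\leq1$ otherwise. This gives
$$Z(x)\leq\frac{Z(x)}2+\sum_{k\geq k_0}\frac{2\exp(k^{J+1/5})}{\Omega(k)}I_k(x)+\frac1{\Omega(r_x/2)} .$$
By \eqref{russo}, $\sum_xI_k(x)\leq Ck^d\,\E\lambda(T)$. Summing over $x\in\Lambda$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{stable}}
Let $S,S',D$ be as in the definition of $\preceq$, with $R$ large. We use the interpolating model for the sets $S,S',D^*$. Let $\Lambda_0$ be the set of sites within $r_0$ of $D$. Let $\Lambda$ consist of those $x\in\Lambda_0$ for which $B_{r_0}(x)$ is not contained in the interior of $S^*\cup S'^*$. The last sum in Lemma \ref{key} is then at most $Ce^{-cR^d}$.

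Give the $\eta_y$ the parameter $p\in[0,\ep]$ on $\Lambda$. For the sign $+$ in \eqref{Theta}, use the parameter $\ep$ on $\Lambda_0\setminus\Lambda$ and $0$ outside $\Lambda_0$. For the sign $-$, use $0$ on $\Lambda_0\setminus\Lambda$ and $\ep$ outside $\Lambda_0$.

Let $t=a+t_0$, where $a\in[u-2\delta,u-\delta]$ and $t_0$ has a smooth density supported in $[0,\delta]$. Put $F(p,a)=\PP_p(A)$. Then $\partial_aF=-\E\lambda(T)$. If $\eta_x$ is pivotal for $A$, then $\Piv_{k_0}(x)$ holds. So Russo's formula and Lemma \ref{key} give
$$|\partial_pF|\leq-C\partial_aF+Ce^{-cR^d}.$$
Take $\ep\leq\min(\frac12,\delta/C)$ and integrate along the two diagonals of the rectangle of parameters. We obtain
\begin{align*}
\PP_\ep(T>u)&\leq\PP_0(T>u-2\delta)+Ce^{-cR^d},\\
\PP_0(T>u)&\leq\PP_\ep(T>u-2\delta)+Ce^{-cR^d}.
\end{align*}

For the sign $+$ we use the first inequality. A connection in $(\ecal_u\oplus\ep)\cap D$ implies $T>u$ at $p=\ep$. At $p=0$, a path on which $\Theta>u-2\delta$ has a subpath from $S^*$ to $S'^*$ which meets none of the remaining functions $\eta_y\vartheta_y$. On that subpath $H>u-3\delta=v$.

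For the sign $-$ we use the second inequality. A connection in $\ecal_u\cap D$ implies $T>u$ at $p=0$. At $p=\ep$, a path on which $\Theta>u-2\delta$ lies in $\ecal_v$ and avoids every $q_y$ with $\eta_y=1$. It has a subpath from $S^*$ to $S'^*$ which also avoids all $q_y$ with $y\in\Lambda_0\setminus\Lambda$. That subpath lies in $\ecal_v\ominus\ep$. \qed

\section{A model with finite range of dependence}\label{FINITE}

Let $\phi_{y,j}$ be $\phi_y$ multiplied by a continuous radial cutoff about $y$, equal to $1$ on $B_j(y)$ and to $0$ outside $B_{j+1}(y)$. Put $f^{(r)}=\sum_y\xi_y\phi_{y,r}$. The law of $|f^{(r)}|$ is $\Z^d$-invariant.

\begin{prop}\label{compare}
Let $0<v<u$. There are $r$ and $\ep\in(0,\frac14)$ such that
$$\wcal=(\wcal_0\ominus\ep)\oplus\ep,\qquad\text{where }\ \wcal_0=\{|f^{(r)}|>\tfrac{u+v}2\},$$
satisfies $\ecal_u\preceq\wcal\ominus\ep$ and $\wcal\oplus\ep\preceq\ecal_v$.
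\end{prop}

\begin{proof}
Let $\delta=(u-v)/6$. By Proposition \ref{stable} we can choose $\ep$ so that $\ecal_u\preceq\ecal_{u-\delta}\ominus3\ep$ and $\ecal_{v+\delta}\oplus3\ep\preceq\ecal_v$. Define
$$\nu^\pm_{y,j}=\tfrac12e^{-j/2}(\phi_{y,j+1}+\phi_{y,j})\pm\tfrac12e^{j/2}(\phi_{y,j+1}-\phi_{y,j}).$$
These functions are supported in $B_{j+2}(y)$ and bounded by $Ce^{-j/2}$. They satisfy
$$\nu^+_{y,j}\otimes\bar\nu^+_{y,j}-\nu^-_{y,j}\otimes\bar\nu^-_{y,j}=\phi_{y,j+1}\otimes\bar\phi_{y,j+1}-\phi_{y,j}\otimes\bar\phi_{y,j}.$$
Let $g^\pm=\sum_y\sum_{j\geq r}\xi_{y,j}\nu^\pm_{y,j}$, with new independent standard Gaussians $\xi_{y,j}$. The covariances telescope, so $f+g^-$ and $f^{(r)}+g^+$ have the same law.

Call $(y,j)$ exceptional if $|\xi_{y,j}|>e^{j/4}$. This has probability $\exp(-e^{j/2})$. For large $r$ we have $|g^\pm|\leq\delta$ outside the exceptional balls $B_{j+2}(y)$. Cover each ball $B_{j+2}(y)$ by at most $Cj^d$ cubes $q_x$, and mark each of these independently with probability $\exp(-e^{j/2}/Cj^d)$. All of them are marked with probability at least $\exp(-e^{j/2})$. Hence the union of the exceptional balls is stochastically dominated by a Bernoulli set of cubes with parameter
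$$\sum_{j\geq r}Cj^d\exp(-e^{j/2}/Cj^d),$$
which is at most $\ep$ for large $r$. This set is independent of $\xi$.

Writing $\leq$ for stochastic domination, we conclude that
$$\ecal_{u-\delta}\ominus\ep\leq\wcal_0\oplus\ep,\qquad\wcal_0\ominus\ep\leq\ecal_{v+\delta}\oplus\ep .$$
Also $(\wcal_0\oplus\ep)\ominus\ep\leq\wcal$. Therefore $\ecal_{u-\delta}\ominus3\ep\leq\wcal\ominus\ep$ and $\wcal\oplus\ep\leq\ecal_{v+\delta}\oplus3\ep$.
\end{proof}

The set $\wcal$ is a function of independent \emph{site variables} $(\xi_y,\eta_y^-,\eta_y^+)$, where $\eta^-$ and $\eta^+$ record the deleted and the added cubes. Fix $r_1$ so that the site variables within $r_1$ of any point $z$ determine $\wcal\cap B_d(z)$.

\begin{lem}\label{dich}
Either $\PP(q_0\lr\partial B_R\text{ in }\wcal)$ decays exponentially in $R$, or $\PP(q_0\lr\partial B_R\text{ in }\wcal\oplus\ep)$ is bounded away from zero.
\end{lem}

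\begin{proof}
This is the argument of \cite{DRT}. Let $K_i=[-i,i]^d$ and $\ep\leq p\leq2\ep-\ep^2$. Let $\theta_i(p)$ be the probability that $q_0\lr\partial K_i$ in $(\wcal_0\ominus\ep)\oplus p$, and put $\theta_0=1$. We have $1-\theta_R\geq c$ for integers $R\geq1$.

The OSSS inequality \cite{OSSS} applies to any algorithm which decides an event by querying independent variables. It bounds the variance $\theta_R(1-\theta_R)$ by $\sum_y\operatorname{Rev}_y\operatorname{Inf}_y$. Here $\operatorname{Rev}_y$ is the probability that the site $y$ is queried, and $\operatorname{Inf}_y$ is the probability that resampling it changes the outcome. Choose $i\in\{1,\dots,R\}$ uniformly, and explore cube by cube the components in $K_R$ which meet $\partial K_i$. A site is queried only if a cube at bounded distance from it meets $\partial K_i$ or is connected to $\partial K_i$. Hence $\operatorname{Rev}_y\leq CR^{-1}\sum_{i<R}\theta_i$.

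Suppose that resampling $y$ changes the outcome. Set $\eta^-=1$ and $\eta^+=0$ at all sites within $2r_1$ of $y$. The connection then fails. Now switch these $\eta^+$ on, one at a time. At the end the connection holds, so one of them was pivotal on the way. Each of the intermediate patterns has probability at least $c$. By Russo's formula, $\sum_y\operatorname{Inf}_y\leq C\theta_R'$.

Thus $\theta_R'\geq cR\,\theta_R/\sum_{i<R}\theta_i$. By \cite[Lemma 3.1]{DRT}, this inequality yields a point $p_1$ of our interval such that $\theta_R(p)$ decays exponentially for $p<p_1$ and has a positive limit for $p>p_1$. Apply this at the two endpoints.
\end{proof}

\section{Proof of Theorem \ref{model}}

We will use the following observation twice. Suppose that $B_\rho\lr\partial B_{\rho'}$ in $\ecal_v$ for all large $\rho'$. Then for each $v'<v$, an unbounded component of $\ecal_{v'}$ meets $B_\rho$. This is because only finitely many components of $\ecal_{v'}$ meet the compact set $\{H\geq v\}\cap B_\rho$.

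\subsection{Levels above $u_c$}
Let $u>v>u_c$, and take $\wcal$ from Proposition \ref{compare}. Suppose that the second alternative of Lemma \ref{dich} holds. Since $\wcal\oplus\ep\preceq\ecal_v$, there is a large $\rho$ such that $\PP(B_\rho\lr\partial B_{\rho'}\text{ in }\ecal_v)\geq c$ for all large $\rho'$. By the observation, $\theta(v')>0$ for all $v'<v$. This contradicts $v>u_c$. So the first alternative holds. A union bound and the relation $\ecal_u\preceq\wcal$ now give part (a).

\subsection{Connections in a prescribed direction}

\begin{lem}\label{dir}
Let $0<u<u_c$. For $a\geq2$ and $|z|\geq1000a$,
$$\PP\big(B_a\lr B_{|z|/500}(z)\text{ in }\ecal_u\cap B_{1.01|z|}\big)\geq1-C/\log a .$$
\end{lem}

\begin{proof}
Fix $u'\in(u,u_c)$. For $x\in\Z^d$ let $T_x$ be the supremum of $\min_PH$ over paths $P\subset B_{|z|}(x)$ from $x$ to $B_{|z|/1000}(x+z)$. The sphere $\partial B_{|z|}$ is covered by a bounded number of unitary images of $B_{|z|/1000}(z)$. So $\PP(T_x>u')\geq c\,\theta(u')$.

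Let $\Psi$ be a Lipschitz function with values in $[0,1]$, equal to $0$ below $u$ and to $1$ above $u'$. Let $Y$ be the average of $\Psi(T_x)$ over $x\in\Z^d\cap B_a$. Then $\E Y\geq c$, and $Y>0$ implies the required connection.

As in \eqref{russo}, $\sum_y|\nabla_{\xi_y}\Psi(T_x)|\leq C$. Let $\partial_i$ run over the derivatives in the real and imaginary parts of the $\xi_y$, and put $\mu_i=\|\partial_iY\|_1$. Then $|\partial_iY|\leq C$ and $\sum\mu_i\leq C$. By stationarity, $\mu_i\leq Ca^{-d}$. Talagrand's inequality for Gaussian measures \cite{CL} states that
$$\operatorname{Var}Y\leq C\sum_i\frac{\|\partial_iY\|_2^2}{1+\log(\|\partial_iY\|_2/\|\partial_iY\|_1)} .$$
If $\|\partial_iY\|_2\leq\mu_i^{3/4}$, the $i$th term is at most $\mu_i^{3/2}$. Otherwise it is at most $C\mu_i/\log(1/\mu_i)$. Thus $\operatorname{Var}Y\leq C/\log a$, and Chebyshev's inequality completes the proof.
\end{proof}

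\subsection{Renormalization}

\begin{prop}\label{super}
Let $0<v<u_c$.
\begin{enumerate}
\item[(i)] For $\rho'\geq2\rho$, we have $\PP(B_\rho\lr\partial B_{\rho'}\text{ in }\ecal_v)\geq1-Ce^{-c\rho^{d-1}}$.
\item[(ii)] For each $\gamma>0$ there is $\rho_0$ with the following property. For all large $\rho$ and all $z,z'\in B_\rho$ with $|z-z'|\geq3\rho_0$,
$$\PP(B_{\rho_0}(z)\lr B_{\rho_0}(z')\text{ in }\ecal_v\cap B_{d\rho})\geq1-\gamma .$$
\end{enumerate}
\end{prop}

\begin{proof}
Fix $u\in(v,u_c)$ and take $\wcal$ from Proposition \ref{compare}. We run the construction of \cite{GM} in $\wcal\oplus\ep$, with scales $1\ll a\ll R$. A \emph{seed} at $x\in R\Z^d$ is a ball $B_{2a}(z)$ with $|z-x|\leq R/10$. Let $x'$ be a neighbor of $x$ in $R\Z^d$. By Lemma \ref{dir} and Proposition \ref{compare}, every seed at $x$ satisfies
\begin{equation}\label{seed}
\PP\big(B_{2a}(z)\lr B_{R/100}(x')\text{ in }(\wcal\ominus\ep)\cap B_{2R}(x)\big)\geq1-C/\log a .
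\end{equation}

Let $\mathbb G$ be a finite cube in $R\Z^d$, and let $D$ be its open $3R$-neighborhood. Let $S\subset D$ be a ball. To each edge of $\mathbb G$ we attach two independent \emph{layers}. A layer contains each cube $q_y^+$ within $3R$ of the edge, independently, with probability $\ep'$. Each cube is eligible for a number of layers bounded in terms of $d$. So we can fix $\ep'>0$, independently of $a$ and $R$, such that the union of $\wcal$ and all the layers is dominated by $\wcal\oplus\ep$.

We add the layers gradually. At any stage, consider the union of $\wcal$ and the layers added so far, intersected with $D$. Let $\kcal$ be the union of $S$ and the components of this set which meet $S$. It is path connected. Initially we declare a vertex \emph{reached} if $S$ contains a seed at it. We then repeatedly choose an untested edge $xx'$ with $x$ reached and $x'$ not reached, and add its two layers. The test succeeds, and $x'$ is reached, if $\kcal$ now contains a seed at $x'$.

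We claim that for any $\gamma'>0$ the scales can be chosen so that each test succeeds with conditional probability at least $1-\gamma'$.

Before a test, condition on the layers already added and on the site variables within $r_1$ of $\kcal$. These data are found by exploring $\kcal$, and they determine all earlier tests. The other site variables keep their product law. Let $\mathcal N$ be the closed $2r_1$-neighborhood of $\kcal$. Then $\wcal\setminus\mathcal N$ has the law it would have for a deterministic set $\mathcal N$.

Suppose first that $\mathcal N$ misses $B_{R/100}(x')$. Let $\mathcal Z$ be the set of sites $y$ such that $q_y$ meets $\mathcal N$ and
$$q_y\lr B_{R/100}(x')\quad\text{in }(\wcal\cap B_{2R}(x))\setminus\mathcal N .$$
The set $\mathcal N$ contains a seed at $x$. In an unconditioned copy of $\wcal$, deleting the $q_y$ with $y\in\mathcal Z$ destroys the connection in \eqref{seed} for that seed. To see this, follow a path after its last visit to $\mathcal N$. Hence for every $j$,
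$$\PP(|\mathcal Z|\leq j)\leq C\ep^{-j}/\log a .$$
For $y\in\mathcal Z$ the ball $B_{2r_1+d}(y)$ contains $q_y$ and meets $\kcal$. The first layer covers this ball with probability at least $c$, independently for well separated $y$. Choose $j$ large, and then $a$ large. With probability at least $1-\gamma'/2$, the set $\kcal$ meets $B_{R/50}(x')$ after the first layer is added. If $\mathcal N$ meets $B_{R/100}(x')$, this is true from the start.

Once $\kcal$ meets $B_{R/50}(x')$, it contains $cR/a$ points of $B_{R/10}(x')$ at mutual distances at least $10a$. The second layer covers the balls of radius $2a$ about these points independently, each with probability at least $c(a)>0$. Choosing $R$ large proves the claim.

By the claim, the set of reached vertices dominates the cluster of the initial vertices in Bernoulli bond percolation on $\mathbb G$ with parameter $1-\gamma'$. For that model, Peierls' argument gives two facts \cite{Gr,DP}. For small $\gamma'$, a cube of side $i$ fails to be joined to infinity with probability at most $Ce^{-ci^{d-1}}$. Also, any two vertices of a cube are joined inside it with probability tending to one, uniformly, as $\gamma'\to0$.

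Take $S=B_\rho$ and $\mathbb G$ very large. The first fact gives (i) for $\wcal\oplus\ep$. Next take $S=B_{dR}(z)$ and $\mathbb G=R\Z^d\cap[-\rho-CR,\rho+CR]^d$. For $\rho\gg R$, the second fact shows that $S\lr B_{dR}(z')$ in $(\wcal\oplus\ep)\cap B_{0.9d\rho}$ with probability close to one. The relation $\wcal\oplus\ep\preceq\ecal_v$ transfers both statements to $\ecal_v$, after a change of the radii by a few percent.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{unique}
For each $u>0$, almost surely $\ecal_u$ has at most one unbounded component.
\end{prop}

\begin{proof}
\emph{Step 1: regularity.} The vector $(H(z),\nabla H(z))\in\R^{d+1}$ has a bounded density near $(u,0)$. By Bulinskaya's lemma, $u$ is almost surely a regular value. Put $\varkappa=2d+1$. We claim that almost surely
\begin{equation}\label{transv}
|H(z)-u|+|\nabla H(z)|\geq|z|^{-\varkappa}\qquad\text{for all large }|z|.
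\end{equation}
Almost surely, for large $R$, the first two derivatives of $H$ are bounded by $R$ on $B_{3R}\cap\{H\geq u/2\}$. A violation of \eqref{transv} with $R\leq|z|\leq2R$ then produces a ball of radius $R^{-\varkappa-1}$ on which the left side is at most $3R^{-\varkappa}$. The expected volume of such points in $B_{3R}$ is $O(R^{d-\varkappa(d+1)})$. By Markov's inequality such a ball exists with probability $O(1/R)$. Summing over dyadic $R$ proves \eqref{transv}.

Let $\Phi$ be the time-one map of the vector field $\nabla H^2/(1+|\nabla H^2|^2)^{1/2}$. It moves points by at most $1$, and $H$ does not decrease along trajectories. By \eqref{transv},
\begin{equation}\label{push}
H(\Phi(z))>u\qquad\text{if $|z|$ is large and }H(z)\geq u-|z|^{-3\varkappa}.
\end{equation}
Indeed, otherwise $H$ would grow at rate at least $c|z|^{-2\varkappa}$ along the whole trajectory.

\emph{Step 2: no component has three ends.} We say that an open set has at least $j$ ends if removing some ball leaves at least $j$ unbounded components. We use the count of Burton and Keane \cite{BK}; see \cite[\S3]{Se2} for the continuum version.

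Suppose that a component of $\ecal_u$ has at least three ends with positive probability. Then for some $R$ the ball $B_R$ is a trifurcation with positive probability. This means that deleting one component of $\ecal_u\cap B_R$ splits the component of $\ecal_u$ containing it into at least three unbounded parts. Among disjoint translates of $B_R$ in $B_{\rho-1}$, the expected number of trifurcations is then at least $c\rho^d$. But this number is at most the number of components of $\ecal_u\cap\partial B_\rho$. Each such component contains a critical point of $H|_{\partial B_\rho}$ with value above $u$. By the Kac--Rice formula, the expected number of these points is $O(\rho^{d-1})$. This is a contradiction.

\emph{Step 3: merging.} For positive integers $a,K$ put
$$\beta(z)=(1+|z|^2/a^2)^{-2\varkappa},\qquad g=f+K\,\Pi(\beta f).$$
The operator $\Pi\beta\Pi$ is positive and of trace class, because $\beta$ is integrable. By Kakutani's theorem, applied in an eigenbasis, the laws of $g$ and $f$ are equivalent. So each almost sure property of $f$ holds for all these functions $g$ simultaneously.

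We have $|\beta(z')-\beta(z)|\leq C\beta(z)(1+|z-z'|)^{C}/(a+|z|)$. Also $|f(z)|\leq X(1+|z|)^{1/2}$ for a finite random variable $X$. Hence
$$|\Pi(\beta f)-\beta f|\leq CXa^{-1/2}\beta,\qquad|g|\geq|f|+K\beta\,(|f|-CXa^{-1/2}).$$
So $\ecal_u\subset\{|g|>u\}$ if $a$ is large. If $a$ and then $K$ are large, the set $\{|g|>u\}$ also contains any given compact set on which $f\neq0$. The complement of the zero set of $f$ is connected. Thus any finitely many points of $\ecal_u$ lie in one component of $\{|g|>u\}$, for a suitable $g$.

On the other hand, $|g-f|\leq|z|^{-3\varkappa}$ for large $|z|$. By \eqref{push}, for large $R$ the map $\Phi$ sends $\{|g|>u\}\setminus B_{R+1}$ into $\ecal_u\setminus B_R$. So two points of $\ecal_u$ which are joined in the first set are joined in the second.

Suppose that $\ecal_u$ has at least $j$ ends. Since $u$ is a regular value, we can represent them by $j$ paths tending to infinity. By the last two paragraphs, for some $g$ a single component of $\{|g|>u\}$ has at least $j$ ends. Step 2 therefore shows that $\ecal_u$ has at most two ends almost surely.

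By ergodicity, the number of unbounded components is almost surely constant. Suppose that it is two. Then some set $\{|g|>u\}$ has two unbounded components, one of them with two ends. That makes three ends in all, which is impossible.
\end{proof}

\subsection{Levels below $u_c$}
Part (b) follows from Proposition \ref{unique}, from Proposition \ref{super}(i) at a level $v\in(u,u_c)$, and from the observation at the start of this section.

We turn to (c). If $0\in\ccal_u$, a compact path in $\ecal_u$ joins $0$ to $\ccal_v\subset\ccal_u$. So $0\in\ccal_{u'}$ for some $u'>u$, and $\theta$ is right continuous. Next suppose that $0\in\ccal_{u'}$ for all $u'<u$. By compactness, for every $R$ a connected subset of $\{H\geq u\}$ joins $0$ to $\partial B_R$. Almost surely $H(0)\neq u$ and $u$ is a regular value. Then $\Phi$ maps this subset into the component of $0$ in $\ecal_u$, so $0\in\ccal_u$. Thus $\theta$ is left continuous.

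Finally, fix $v\in(u,u_c)$ and $\gamma'>0$. Take $\rho_0$ from Proposition \ref{super}(ii), with error $\gamma'$. By uniqueness and compactness there is $\rho_1>\rho_0$ for which the following has probability at least $1-\gamma'$: any two points of $B_{\rho_0}$ which are joined to $\partial B_{\rho_1}$ in $\ecal_v$ are joined to each other in $\ecal_u\cap B_{\rho_1}$. For large $R$ and $z,z'\in B_R$ with $|z-z'|>3\rho_1$, it follows that
$$\PP(z,z'\in\ccal_v,\text{ and they are not joined in }\ecal_u\cap B_{dR})\leq3\gamma' .$$
As $\gamma'$ is arbitrary, the expected measure of such pairs is $o(R^{2d})$. So one component of $\ecal_u\cap B_{dR}$ contains $\ccal_v\cap B_R$ up to a volume which is $o(R^d)$ in probability. The expected volume of $(\ccal_u\setminus\ccal_v)\cap B_R$ is $(\theta(u)-\theta(v))\vol B_R$. Letting $v\downarrow u$ completes the proof. \qed

\section{General K\"ahler manifolds: Proof of Theorem \ref{main}}

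We first treat the normalized Gaussian ensemble. Recall that distances have been multiplied by $\sqrt n$. Volumes are measured by $dV$.

\subsection{Small islands}
Let $u>u_c$. Call $x\in M$ bad if $B_{R/2}(x)\lr\partial B_R(x)$ in $\{H_n>u\}$. Apply (S1) and Theorem \ref{model}(a) at a level between $u_c$ and $u$. If $R$ and then $n$ are large, each point is nearly bad with arbitrarily small probability.

Take a maximal $R/10$-separated net in $M$, and join its points when they are within distance $R$. This graph has bounded degree and $O(n^m)$ vertices. A component of $\{H_n>u\}$ of diameter at least $(j+3)R$ produces a connected set of $j$ bad vertices. By \eqref{peierls} this has probability at most $Cn^m(C\gamma_1)^j$. Taking $j$ to be a large multiple of $\log n$ proves (a).

\subsection{The continent}
Let $0<u<u_c$, $\theta=\theta(u)$ and $0<\gamma<\theta/3$. We use scales $1\ll a\ll\rho$ and put $R=2d\rho$. Let $\acal$ be the set of $z\in M$ such that $z\lr\partial B_a(z)$ in $\{H_n>u\}$. Call $x$ \emph{good} if the following two conditions hold, and bad otherwise.
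\begin{enumerate}
\item Some component $\ccal(x)$ of $\{H_n>u\}\cap B_R(x)$ fills a fraction at least $\theta-\gamma$ of every ball $B_{\rho/4}(y)$ with $y\in B_{\rho/2}(x)$.
\item The set $\acal$ fills a fraction at most $\theta+\gamma$ of $B_{\rho/4}(x)$.
\end{enumerate}

By Theorem \ref{model}(c) and the ergodic theorem, we can choose $\delta>0$, then $a$, then any large $\rho$, so that with probability at least $1-\gamma$ the model landscape $H$ satisfies both conditions with room to spare. Namely, (1) holds at level $u+\delta$ inside $B_{d\rho}$, and (2) holds at level $u-\delta$ with $a/2$ in place of $a$, both with $\gamma/2$ in place of $\gamma$. Condition (1) is increasing in the landscape and condition (2) is decreasing. The metric on $B_R(x)$ tends to the Euclidean one. So by (S1), each point is nearly bad with probability at most $2\gamma$ for large $n$. Thus \eqref{peierls} holds, and we can arrange that $\gamma_1\to0$ as $\gamma\to0$.

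Let $x$ and $y$ be good points within distance $\rho/2$. Since $\rho\gg a$, both $\ccal(x)$ and $\ccal(y)$ are contained in $\acal$. They intersect in $B_{\rho/4}(y)$, because $2(\theta-\gamma)>\theta+\gamma$.

Cover $M$ by the interiors of finitely many fixed coordinate cubes. In each cube take a $cR$-separated cubical grid whose cells have diameter at most $\rho/2$. Suppose that two good points of a grid are not joined by a path of good points. Then they are separated in the grid by a set of bad points which is connected when diagonal steps are allowed \cite[Lemma 2.1]{DP}. If this set has $j$ elements, it lies within $Cj$ steps of one of the two points. By \eqref{peierls} this has probability at most $\sum_j(Cj)^d(C\gamma_1)^j\leq C\gamma_1$.

Any two points $x,y\in M$ can be linked through a bounded number of overlapping cubes. Hence, with probability at least $1-C\gamma_1$, both are good and $\ccal(x),\ccal(y)$ lie in the same component of $\{H_n>u\}$.

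Choose $x,y$ independently and uniformly in $M$, and then $z,z'$ uniformly in $B_{\rho/4}(x)$ and $B_{\rho/4}(y)$. The pair $(z,z')$ has density $1+o(1)$. Therefore
$$\E\sum_iV_i^2\geq(\theta-\gamma)^2(1-C\gamma_1)-o(1).$$
Averaging condition (2) over $x$ gives $\E(\vol\acal-\theta)_+\leq3\gamma+o(1)$. A component which is not contained in $\acal$ lies in a ball of radius $a$, so its volume is $o(1)$. Hence
$$V_1+V_2\leq\vol\acal+o(1),\qquad\sum_iV_i^2\leq V_1\vol\acal+o(1).$$
Let $n\to\infty$ and then $\gamma\to0$. We get $\E(V_1+V_2-\theta)_+\to0$ and $\liminf\E V_1\geq\theta$. This proves (b).

\subsection{Riemann surfaces}
Let $m=1$, and define good points at a level $u'\in(u,u_c)$. With probability tending to one, no diagonally connected set of bad grid points has more than $C\log n$ elements. By planar duality, every $z\in M$ is then surrounded by a circuit of good points at distances between $2R$ and $C\log n$ from $z$. The sets $\ccal(x)$ along this circuit contain a closed curve in $\{H_n>u'\}$ which winds around $z$. So all components of $\{H_n\leq u'\}$ have diameter at most $C\log n$.

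Choose a regular value $u''\in(u,u')$ of $H_n$. Filling the holes of the components of $\{H_n\leq u''\}$ gives finitely many closed discs of diameter at most $C\log n$. Any two of them are nested or disjoint. The complement of their union is connected and lies in $\{H_n>u\}$. Every other component of $\{H_n>u\}$ lies in one of the discs. Together with (b), this proves (c).

\subsection{The spherical ensemble}
If $s_n$ is a normalized Gaussian section, then $s_n/\|s_n\|$ has the spherical law, and $\|s_n\|\to1$ in probability. Its excursion set at level $u$ is $\{H_n>u\|s_n\|\}$. With probability tending to one, this lies between the Gaussian excursion sets at the levels $u+\delta$ and $u-\delta$. The largest diameter, $V_1$ and $V_1+V_2$ are monotone under inclusion. So (a) and (b) follow from the Gaussian case and the continuity of $\theta$. The proof of (c) applies to all levels below $u'$ at once, and in particular to $u\|s_n\|$. \qed

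\begin{thebibliography}{DGRS}

\bibitem[BSZ]{BSZ} P. Bleher, B. Shiffman and S. Zelditch, Universality and scaling of correlations between zeros on complex manifolds, Invent. Math. 142 (2000), 351--395.

\bibitem[BK]{BK} R. M. Burton and M. Keane, Density and uniqueness in percolation, Comm. Math. Phys. 121 (1989), 501--505.

\bibitem[CL]{CL} D. Cordero-Erausquin and M. Ledoux, Hypercontractive measures, Talagrand's inequality, and influences, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012, 169--189.

\bibitem[DP]{DP} J.-D. Deuschel and A. Pisztora, Surface order large deviations for high-density percolation, Probab. Theory Related Fields 104 (1996), 467--482.

\bibitem[DM]{DM} V. Dewan and S. Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, Probab. Theory Related Fields 185 (2023), 41--88.

\bibitem[DGRS]{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo, Equality of critical parameters for percolation of Gaussian free field level sets, Duke Math. J. 172 (2023), 839--913.

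\bibitem[DRT]{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, Ann. of Math. 189 (2019), 75--99.

\bibitem[FZ1]{FZ1} R. Feng and S. Zelditch, Critical values of random analytic functions on complex manifolds, arXiv:1212.4762.

\bibitem[FZ2]{FZ2} R. Feng and S. Zelditch, Median and mean of the supremum of $L^2$ normalized random holomorphic fields, arXiv:1303.4096.

\bibitem[GaM]{GaM} J. B. Garnett and D. E. Marshall, \emph{Harmonic Measure}, Cambridge Univ. Press, 2005.

\bibitem[Gr]{Gr} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem[GM]{GM} G. Grimmett and J. Marstrand, The supercritical phase of percolation is well behaved, Proc. Roy. Soc. London Ser. A 430 (1990), 439--457.

\bibitem[Gro]{Gro} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem[MM]{MM} X. Ma and G. Marinescu, Exponential estimate for the asymptotics of Bergman kernels, Math. Ann. 362 (2015), 1327--1347.

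\bibitem[Mu]{Mu} S. Muirhead, Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition, arXiv:2206.10724.

\bibitem[MRV]{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler, The phase transition for planar Gaussian percolation models without FKG, Ann. Probab. 51 (2023), arXiv:2010.11770.

\bibitem[MW]{MW} S. Muirhead and I. Wigman, The giant component of excursion sets of spherical Gaussian ensembles: existence, uniqueness, and volume concentration, arXiv:2406.09659.

\bibitem[OSSS]{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio, Every decision tree has an influential variable, Proc. 46th IEEE FOCS (2005), 31--39.

\bibitem[Ri]{Ri} A. Rivera, Talagrand's inequality in planar Gaussian field percolation, arXiv:1905.13317.

\bibitem[RV]{RV} A. Rivera and H. Vanneuville, The critical threshold for Bargmann--Fock percolation, arXiv:1711.05012.

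\bibitem[Se1]{Se1} F. Severo, Sharp phase transition for Gaussian percolation in all dimensions, arXiv:2105.05219.

\bibitem[Se2]{Se2} F. Severo, Uniqueness of unbounded component for level sets of smooth Gaussian fields, arXiv:2208.04340.

\bibitem[SZ]{SZ} B. Shiffman and S. Zelditch, Random polynomials of high degree and Levy concentration of measure, Asian J. Math. 7 (2003), 627--646.

\bibitem[Su]{Su} J. Sun, Expected Euler characteristic of excursion sets of random holomorphic sections on complex manifolds, arXiv:1103.4598.

\end{thebibliography}
\end{document}
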